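\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage{fullpage}

\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\cEin}{\mathbf{Ein}}
\newcommand{\nEin}{\mathbf{Ein}^{-}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{thm-a}{Theorem A}
\newtheorem*{cor-a}{Corollary A}
\newtheorem*{thm-b}{Theorem B}
\newtheorem*{thm-c}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{On modified Einstein tensors and negative Ricci pinching of compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Riemannian $n$-manifold and a real number $k$, let $\Ein_k=\Scal\,g-k\,\Ric$. Labbi used the positivity of these tensors for $k<n$ to measure the distance of a compact manifold from carrying a positive Einstein metric. For $k>n$ their positivity is a pinching condition on negative Ricci curvature, which tends to the Einstein condition as $k$ decreases to $n$. We prove that every compact manifold of dimension $n\geq 5$ has a metric with $\Ein_k>0$ whenever $k>n+\sqrt{n-2}$. More precisely, it has metrics of negative Ricci curvature for which, at each point, $n-1$ of the Ricci eigenvalues are as close to each other in ratio as we wish, and the last one exceeds them by a factor of at most $1+\sqrt{n-2}+\eps$. In particular every such manifold has a metric with negative definite Schouten tensor, which is false in dimensions $3$ and $4$. The bound $n+\sqrt{n-2}$ also holds for orientable $3$-manifolds, and it is optimal for all the non-hyperbolic ones. We end with some open questions.
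\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a Riemannian manifold of dimension $n\geq 3$, with Ricci tensor $\Ric$ and scalar curvature $\Scal$. Labbi \cite{Labbi} studied the {\sl modified Einstein tensors}
\[
\Ein_k=\Scal\,g-k\,\Ric ,
\]
and attached to a compact manifold $M$ the supremum $\cEin(M)\in[0,n]$ of those $k\in(0,n)$ for which some metric has $\Ein_k>0$. This smooth invariant equals $n$ when $M$ has a positive Einstein metric. It is $0$ when $M$ has no metric of positive scalar curvature, and it is at most $n-1$ when $\pi_1(M)$ is infinite.

The range $k>n$ was set aside in \cite{Labbi}, because there $\Ein_k>0$ forces negative scalar curvature. However, many manifolds can only be Einstein with a negative constant. So this is the range relevant to the classical question whether {\sl every} compact manifold of dimension at least five carries an Einstein metric \cite{Besse}. We show that every such manifold comes close.

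Throughout, $M$ is smooth, compact, connected and without boundary. It need not be orientable.

\subsection{Positivity of $\Ein_k$ for $k>n$}
We write $\mu_1\leq\dots\leq\mu_n$ for the eigenvalues of $-\Ric$ at a point. The eigenvalues of $\Ein_k$ are $k\mu_i-(\mu_1+\dots+\mu_n)$. Hence, for $k>n$,
\begin{equation}\label{basic}
\Ein_k>0\iff \mu_1>0\ \text{ and }\ \mu_1+\dots+\mu_n<k\,\mu_1 .
\end{equation}
This condition becomes stronger as $k$ decreases, and it holds for all $k>n$ exactly when $g$ is Einstein with negative constant. The value $k=2n-2$ is distinguished, because the Schouten tensor is
\begin{equation}\label{schouten}
A=\frac1{n-2}\Bigl(\Ric-\frac{\Scal}{2(n-1)}\,g\Bigr)=-\frac{\Ein_{2n-2}}{2(n-1)(n-2)} .
\end{equation}

\begin{definition}
The negative counterpart of Labbi's invariant is
\[
\nEin(M)=\inf\{k>n:\ M \text{ has a metric with } \Ein_k>0\}.
\]
\end{definition}

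Thus $\nEin(M)\geq n$, with equality if $M$ has a negative Einstein metric.

\subsection{Earlier work}
Gao and Yau \cite{GY}, and then Brooks \cite{Brooks}, constructed metrics of negative Ricci curvature on compact $3$-manifolds. Lohkamp \cite{Lohkamp} proved that for each $n\geq3$ there are constants $a(n)>b(n)>0$ such that every $n$-manifold has a complete metric with $-a(n)<\Ric<-b(n)$. This gives $\nEin(M)\leq n\,a(n)/b(n)$. The constants come from a covering argument and are not explicit. As far as we know, this has remained the only pinching theorem valid for all manifolds.

Gursky and Viaclovsky \cite{GV} solved fully nonlinear Yamabe problems under negativity assumptions on the tensors $\Ric-\frac{t}{2(n-1)}\Scal\,g$ with $t<1$. Negative Ricci curvature supplies their hypothesis for $t\leq0$. The case $t=1$ is that of the Schouten tensor.

Much better pinching, and even Einstein metrics, are known on special manifolds derived from hyperbolic ones \cite{GT,Anderson,Bamler,FP}. On the positive side, Einstein metrics were recently found on infinitely many $4$-manifolds \cite{Ozuch,CS,BL}, and Chen and Zhang \cite{CZ} disproved the conjecture of Wolfson discussed in \cite{Labbi}. These results all concern particular manifolds.

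\subsection{Statement of the results}

\begin{thm-a}
Let $M$ be a compact manifold of dimension $n\geq5$ and let $\eps>0$. Then $M$ has a Riemannian metric such that, at every point,
\begin{equation}\label{pinched}
\mu_1>0,\qquad \mu_{n-1}\leq(1+\eps)\,\mu_1,\qquad \mu_n\leq\bigl(1+\sqrt{n-2}+\eps\bigr)\,\mu_1 .
\end{equation}
\end{thm-a}

So every such manifold is almost Einstein in all directions but one. Adding the inequalities and using \eqref{basic} and \eqref{schouten} gives the following.

\begin{cor-a}
Let $M$ be a compact manifold of dimension $n\geq5$.
\begin{enumerate}
\item We have $n\leq\nEin(M)\leq n+\sqrt{n-2}$. In particular $\nEin(M)/n\to1$ as $n\to\infty$, uniformly over all manifolds.
\item $M$ has a metric whose Schouten tensor is negative definite.
\end{enumerate}
\end{cor-a}

The proof does not use Lohkamp's theorem. One of its ingredients is a statement about manifolds with boundary, in which no exceptional direction is needed.

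\begin{thm-b}
Let $C$ be a compact $n$-manifold with a handle decomposition whose indices are all at most $n-2$. Let $\gamma$ be a metric on $\partial C$ and let $\eps>0$. Then the interior of $C$ has a complete metric with $|\Ric+(n-1)g|<\eps$ which equals $dt^2+e^{2t}\gamma$ near infinity.
\end{thm-b}

Dimension four must be excluded from Theorem A, and in dimension three its constant is the right one.

\begin{thm-c}
\begin{enumerate}
\item A compact orientable $3$-manifold $M$ has metrics satisfying \eqref{pinched} for every $\eps>0$. Moreover $\nEin(M)=3$ if $M$ is hyperbolic, and $\nEin(M)=4$ otherwise.
\item If a compact oriented $4$-manifold satisfies $2\chi(M)\leq3|\tau(M)|$, where $\tau$ is the signature, then $\nEin(M)\geq 6>4+\sqrt2$.
\end{enumerate}
\end{thm-c}

\subsection{Plan of the paper}
We cut $M$ into three parts. The first is an Einstein product $Y\times N$, where $N$ is a hyperbolic $3$-manifold with its cusps removed. The second contains the rest of the topology, and Theorem B makes it almost Einstein with a large expanding boundary. The cusps of $Y\times N$ are much too small to be glued to it.

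The third part joins the first two. Along it one circle of the cusp is squeezed, and in exchange all the other directions become arbitrarily large compared with the scale of the curvature. The squeezed circle is the exceptional direction of Theorem A. It has to be very long at the start. We arrange this by passing to a cyclic cover of $N$, in a way that changes neither $M$ nor the second part.

Squeezing a longitude in order to close a short meridian is a three-dimensional idea which goes back to \cite{GY,Brooks} and to work on almost negative curvature \cite{Bavard}. Gluing almost Einstein pieces along large tori follows \cite{GT,Anderson}.

Section 2 constructs the model metrics. Section 3 contains the proofs of Theorems B and A, and Section 4 the proof of Theorem C. Section 5 lists some open questions.

\section{Curvature of collars, cusps and tubes}

We call a metric {\sl $\eps$-pinched} if it satisfies \eqref{pinched}. This condition is invariant under scaling. We call it {\sl $\delta$-Einstein} if $\sup|\Ric+(n-1)g|<\delta$ in the operator norm. A $\delta$-Einstein metric is $\eps$-pinched when $\delta$ is small in terms of $\eps$.

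Constants in $O(\cdot)$ depend only on $n$ unless we say otherwise. We fix a smooth nondecreasing function $\chi_0:\R\to[0,1]$ which is $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$.

\subsection{Expanding collars}
For $g=dt^2+g_t$, let $S=\frac12g_t^{-1}\partial_tg_t$ be the shape operator of the slices and $S'=\partial_tS$. The radial, mixed and tangential parts of the Ricci tensor are
\begin{equation}\label{slice}
\Ric(\partial_t,\partial_t)=-\tr S'-\tr S^2,\quad
\Ric(\partial_t,\cdot)=\operatorname{div}S-d\tr S,\quad
\Ric^{\rm tan}=\Ric(g_t)-S'-(\tr S)S .
\end{equation}
Consequently, for $\delta\leq1$,
\begin{equation}\label{umbilic}
|S-I|,\ |S'|,\ |\nabla S|,\ |\Ric(g_t)|\leq\delta\quad\Longrightarrow\quad|\Ric+(n-1)g|=O(\delta).
\end{equation}

A metric $g$ on the interior of a compact manifold $C$ is {\sl asymptotically hyperbolic} if, for a defining function $x$ of $\partial C$, the tensor $x^2g$ extends to a smooth metric on $C$ for which $|dx|=1$ along $\partial C$. In that case $x$ and a collar can be chosen so that $g=x^{-2}(dx^2+\gamma(x))$, where $\gamma(x)$ is a family of metrics on $\partial C$ which is smooth up to $x=0$ \cite[Section 5]{GL}.

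\begin{lemma}\label{collar}
Let $g$ be a $\delta$-Einstein asymptotically hyperbolic metric on the interior of $C$, and let $\mathcal K$ be a $C^\infty$-compact set of metrics on $\partial C$. There is $t_0$ such that, for every $\gamma\in\mathcal K$, we can change $g$ on a collar to a $\delta$-Einstein metric which equals $dt^2+e^{2t}\gamma$ on $[t_0,\infty)\times\partial C$.
\end{lemma}

\begin{proof}
Put $t=-\log x$, so that $g=dt^2+e^{2t}\gamma(e^{-t})$. Replace $\gamma(e^{-t})$ by
\[
(1-\lambda(t))\,\gamma(e^{-t})+\lambda(t)\,\gamma,\qquad \lambda(t)=\chi_0\bigl((t-t_1)/L\bigr),\quad L\geq 1.
\]
For $t\geq t_1$, the four quantities in \eqref{umbilic} are bounded by a multiple of $L^{-1}+e^{-t_1}$. The multiple depends only on $g$ and $\mathcal K$. Take $L$ and $t_1$ large, and $t_0=t_1+L$.
\end{proof}

\subsection{Enlarging a cusp}
In this subsection $n=d+3$, and $(Y,g_Y)$ is a compact $d$-manifold with $\Ric=-2g_Y$. We allow $Y$ to be a point. The product of $Y$ with a hyperbolic cusp is Einstein, and it is a quotient of
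\begin{equation}\label{cusp}
ds^2+g_Y+e^{-2s}(d\xi^2+d\zeta^2),\qquad s\geq 0,\quad(\xi,\zeta)\in\R^2 .
\end{equation}
The constant in Theorem A comes from the next result.

\begin{proposition}\label{enlarge}
For every $\eps>0$ there is $b>0$ with the following property. There are arbitrarily large numbers $\Lambda$ for which one can find $z\in(0,1]$, $c>0$, $s_1>0$ and an $\eps$-pinched metric on $[0,s_1]\times Y\times\R^2$, invariant under the translations of $\R^2$, which equals \eqref{cusp} near $s=0$ and equals
\begin{equation}\label{end}
c^2\Bigl(ds^2+\Lambda^2e^{2(s_1-s)}\bigl(g_Y+b^2d\xi^2+z^2d\zeta^2\bigr)\Bigr)
\end{equation}
near $s=s_1$.
\end{proposition}

\begin{proof}
We look for a metric
\[
g=e^{-2\varphi}\bigl(ds^2+U^2g_Y+V^2d\xi^2+Z^2d\zeta^2\bigr),
\]
where $\varphi,U,V,Z$ are functions of $s$ with $\varphi(0)=0$ and $U(0)=V(0)=Z(0)=1$. We write $\sigma=\varphi'$, we impose $V'/V=\sigma-1$, and we put
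\[
p=\sigma-U'/U,\qquad w=\sigma-Z'/Z,\qquad H=dp+1+w .
\]
Here $dp$ is the product of $d$ and $p$. With respect to the arclength $e^{-\varphi}ds$, the shape operator of the slices is $-e^{\varphi}\operatorname{diag}(p,\dots,p,1,w)$, and it is parallel along each slice. By \eqref{slice}, the eigenvalues of $-\Ric$ are $e^{2\varphi}$ times
\begin{equation}\label{eigen}
\begin{aligned}
\mu_Y&=2U^{-2}+(H-\sigma)p-p', &\qquad \mu_\xi&=H-\sigma,\\
\mu_s&=dp^2+1+w^2-\sigma H-H', & \mu_\zeta&=(H-\sigma)w-w' .
\end{aligned}
\end{equation}
The first has multiplicity $d$. If $d=0$ it is absent, and $U$ is only an auxiliary function.

\smallskip
{\sl Two families of models.} Put
\[
w_*=1+\sqrt{d+1}=1+\sqrt{n-2},\qquad \sigma_*(w)=\frac{w(w-1)}{d+w}.
\]
The function $\sigma_*$ increases from $0$ to $1$ on $[1,w_*]$. For $w\in[1,w_*]$ and $\sigma=\sigma_*(w)$, consider the two cases
\[
\text{(I)}\quad p=\sigma,\quad 2U^{-2}=(1-\sigma)(H-\sigma);\qquad\qquad
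\text{(II)}\quad p=1,\quad U^{-2}=0 .
\]
Insert these values in \eqref{eigen} and omit the derivatives. In both cases $\mu_Y=\mu_\xi$, and
\[
\mu_s-\mu_\xi=dp\,(p-\sigma-1)+w^2-w-\sigma w=w(w-1)-\sigma(d+w)=0 .
\]
So the model values satisfy
\begin{equation}\label{model}
\mu_Y=\mu_s=\mu_\xi\geq1,\qquad \mu_\zeta=w\,\mu_\xi,\qquad 1\leq w\leq w_* .
\end{equation}
Family (I) starts, at $w=1$, from the cusp \eqref{cusp}. The two families meet at $w=w_*$, where $p=\sigma=1$ and $U^{-2}=0$.

Fix a small $\delta>0$. We construct $g$ in three consecutive steps so that the numbers \eqref{eigen} always differ by $O(\delta)$ from model values. By \eqref{model}, $g$ is then $\eps$-pinched if $\delta$ is small enough. In each step the prescribed functions are constant near the ends of the interval, so the steps join smoothly.

\smallskip
{\sl Step 1.} Let $w(s)$ increase from $1$ to $w_*-\delta$. Put $\sigma=\sigma_*(w)$, and define $U$ as a function of $w$ by the formula in (I), with $H$ replaced by $d\sigma+1+w$. This function is smooth and positive on the compact interval $[1,w_*-\delta]$, and it equals $1$ at $w=1$. So $g$ equals \eqref{cusp} near $s=0$.

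The difference $p-\sigma=-U'/U$ is a smooth function of $w$ times $w'$. If $w$ varies slowly enough, then $|p-\sigma|$, $|p'|$ and $|w'|$ are at most $\delta$, and we stay within $O(\delta)$ of family (I). At the end of this step
\[
p=\sigma=1-O(\delta),\qquad U^{-2}=O(\delta).
\]
From now on we prescribe $(p,\sigma,w)$ and obtain $U,V,Z$ by integration.

\smallskip
{\sl Step 2.} On an interval of length one, move $(p,\sigma,w)$ to $(1,1+\delta,w_*)$ along a straight segment, parametrized by $\chi_0$. Then keep these values on an interval of length $L$.

The derivatives of $p$ and $w$ are $O(\delta)$. Since $\sigma\geq p$, the function $U$ does not decrease, so $U^{-2}$ remains $O(\delta)$. Hence we stay within $O(\delta)$ of the point where the two families meet, however large $L$ is. Across the interval of length $L$, both $U$ and $V$ are multiplied by $e^{\delta L}$, and $Z/U$ is multiplied by $e^{(1-w_*)L}$.

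\smallskip
{\sl Step 3.} Keep $p=1$. On an interval of length one, lower $\sigma$ from $1+\delta$ to $1$, again using $\chi_0$. Then let $w$ decrease from $w_*$ to $1$ with $|w'|\leq\delta$ and $\sigma=\sigma_*(w)$. These choices are independent of $L$. Thus, for large $L$, we have $U^{-2}\leq\delta$ throughout this step, and we stay within $O(\delta)$ of family (II).

\smallskip
Near the final value $s_1$ we have $\sigma=0$ and $p=w=1$. So $g$ has the form \eqref{end}, where $c$, $\Lambda$, $b$ and $z$ are the values at $s_1$ of $e^{-\varphi}$, $U$, $V/U$ and $Z/U$. The number $b$ does not depend on $L$, while $\Lambda\to\infty$ and $z\to0$ as $L\to\infty$.
\end{proof}

\subsection{A family of Einstein tubes}
We need to deform the hyperbolic tube around a totally geodesic subspace, through Einstein metrics, into a tube with a flat core. Doubly warped Einstein metrics of this kind are classical; see \cite{Bohm,EW}. We include a proof because we need uniformity in the parameter.

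\begin{proposition}\label{tube}
Let $n=j+m$ with $j\geq1$ and $m\geq2$. There are smooth functions $f(r,a)$ and $h(r,a)$ on $[0,\infty)\times[0,1]$ with the following properties.
\begin{enumerate}
\item If $(B,g_B)$ is a $j$-manifold with $\Ric(g_B)=-(j-1)a^2g_B$, then
\[
dr^2+f^2g_{S^{m-1}}+h^2g_B
\]
is a smooth metric on $\R^m\times B$ with $\Ric=-(n-1)g$. The metric $dr^2+f^2g_{S^{m-1}}$ and the function $h$ on $\R^m$ depend smoothly on $a$.
\item We have $h\geq1$, $f(r,1)=\sinh r$ and $h(r,1)=\cosh r$.
\item Put $\alpha=f'/f$ and $\beta=h'/h$, where $'=\partial_r$. As $r\to\infty$, we have $f,h\to\infty$, $\alpha,\beta\to1$ and $\alpha',\beta'\to0$, uniformly in $a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J=f^{m-1}h^j$ and $H=J'/J=(m-1)\alpha+j\beta$. By \eqref{slice}, the tangential Einstein equations are
\begin{equation}\label{ode}
\alpha'+H\alpha=n-1+\frac{m-2}{f^2},\qquad
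\beta'+H\beta=n-1-\frac{(j-1)a^2}{h^2}.
\end{equation}
Write $f=re^{u}$, $h=e^{v}$, $u_1=ru'$ and $v_1=rv'$. Then \eqref{ode} becomes
\begin{align*}
ru_1'&=(1+u_1)\bigl(1-(m-1)(1+u_1)-jv_1\bigr)+(m-2)e^{-2u}+(n-1)r^2,\\
rv_1'&=v_1\bigl(1-(m-1)(1+u_1)-jv_1\bigr)+r^2\bigl(n-1-(j-1)a^2e^{-2v}\bigr).
\end{align*}
Thus $X=(u,u_1,v,v_1)$ solves an analytic system $rX'=\Phi(r^2,X,a)$ with $\Phi(0,0,a)=0$. The matrix $\partial_X\Phi(0,0,a)$ is independent of $a$, and its eigenvalues are $-1$, $-2(m-2)$, $0$ and $-(m-2)$. None of them is a positive integer.

By the Briot--Bouquet theorem, there is a unique power series solution with $X(0)=0$, and it converges near $r=0$. The usual proof by majorants is locally uniform in $a$, so the solution is analytic in $(r,a)$. By uniqueness it is even in $r$. Hence the metric is smooth along $r=0$. For $a=1$, uniqueness gives $f=\sinh r$ and $h=\cosh r$.

We now have $\Ric=-(n-1)g+E\,dr^2$ for a bounded function $E(r)$ near $r=0$. The contracted Bianchi identity gives $(EJ^2)'=0$. Since $J(0)=0$, we get $E=0$. So the radial equation also holds:
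\[
H'+(m-1)\alpha^2+j\beta^2=n-1 .
\]
It implies $H'\leq n-1-H^2/(n-1)$, and hence $H\leq(n-1)\coth r$.

By \eqref{ode}, $(J\alpha)'>0$, and $(J\beta)'\geq mJ$ as long as $h\geq1$. Therefore $\alpha,\beta>0$ and $h\geq1$ for $r>0$. Since $\alpha,\beta\leq H$, the solution exists for all $r$.

All the following estimates are uniform in $a$. For $r\geq1$ the function $H$ is bounded, and the right sides of \eqref{ode} are at least $1$. So $\alpha$ and $\beta$ have a positive lower bound for $r\geq2$, and $f,h\to\infty$. It follows that $(\alpha-\beta)'=-H(\alpha-\beta)+o(1)$, whence $\alpha-\beta\to0$. Then $\alpha'=(n-1)(1-\alpha^2)+o(1)$, whence $\alpha\to1$. Finally \eqref{ode} gives $\alpha',\beta'\to0$.
\end{proof}

\section{Proof of the theorems}

\subsection{Attaching handles, proof of Theorem B}
By Lemma \ref{collar}, it suffices to find an $\eps$-Einstein asymptotically hyperbolic metric on the interior of $C$. A $0$-handle carries the hyperbolic metric. So Theorem B follows by induction from the next statement. For $j=1$ the construction reduces to the boundary connected sum used in \cite{MP}.

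\begin{proposition}\label{handle}
Suppose that the interior of a compact $n$-manifold $C$ has an $\eps$-Einstein asymptotically hyperbolic metric. Then so does the interior of any manifold obtained from $C$ by attaching a handle of index $j$, where $1\leq j\leq n-2$.
\end{proposition}

\begin{proof}
Put $m=n-j\geq2$ and fix a small $\delta>0$.

\smallskip
{\sl Step 1: truncating the tubes.} Take $f,h$ from Proposition \ref{tube}. Choose $R$ so large that, for $r\geq R-1$ and all $a$, the numbers
\[
f^{-1},\quad h^{-1},\quad |\alpha-1|,\quad |\beta-1|,\quad |\alpha'|,\quad |\beta'|
\]
are at most $\delta$. Put $c_1(a)=f(R,a)/\sinh R$ and $c_2(a)=h(R,a)/\cosh R$.

On $[R-1,R]$, the functions $\log f$ and $\log(c_1\sinh r)$ differ by $O(\delta)$ in the $C^2$ norm with respect to $r$. The same holds for $\log h$ and $\log(c_2\cosh r)$. Interpolate these logarithms with $\chi_0(r-R+1)$. We obtain functions $\tilde f,\tilde h$ which equal $f,h$ for $r\leq R-1$, and equal $c_1\sinh r$, $c_2\cosh r$ for $r\geq R$. For $a=1$ they are still $\sinh r$ and $\cosh r$. By \eqref{umbilic}, the metrics of Proposition \ref{tube}(1) become $O(\delta)$-Einstein when $f,h$ are replaced by $\tilde f,\tilde h$.

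\smallskip
{\sl Step 2: letting the parameter vary.} Let $(B,g_B)$ be a $j$-manifold and $a:B\to[0,1]$ a smooth function with
\begin{equation}\label{slow}
|da|+|\nabla da|+\bigl|\Ric(g_B)+(j-1)a^2g_B\bigr|\leq\eta\leq1 .
\end{equation}
We claim that the metric
\begin{equation}\label{varying}
dr^2+\tilde f(r,a)^2g_{S^{m-1}}+\tilde h(r,a)^2g_B
\end{equation}
on $\R^m\times B$ satisfies $|\Ric+(n-1)g|\leq O(\delta)+K\eta$, where $K$ depends only on $n$ and $R$.

To see this, use normal coordinates for $g_B$ at a point of $B$. Compare \eqref{varying} with the metric in which $a$ is frozen at its value at that point and the base has constant curvature $-a^2$. The second derivatives of $g_B$ enter the Ricci tensor linearly, and they contribute $\Ric(g_B)$. So the two Ricci tensors differ by $\Ric(g_B)+(j-1)a^2g_B$ and by terms containing a factor $da$ or $\nabla da$.

For $r\leq R$ the difference is at most $K\eta$ by compactness, since we have a smooth family of metrics and warping functions on a closed ball of $\R^m$. For $r\geq R$ we use \eqref{slice}. The eigenvalues of the shape operator are $\coth r$ and $\tanh r$, the $a$-derivatives of $\log\tilde f$ and $\log\tilde h$ do not depend on $r$, and $\tilde f,\tilde h$ increase with $r$. So a bound of the same form holds for all $r\geq R$. This proves the claim.

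We choose first $\delta$ and then $\eta$ so that \eqref{varying} is $\eps$-Einstein whenever \eqref{slow} holds.

\smallskip
{\sl Step 3: the handle.} Let $S^{j-1}\times D^m\subset\partial C$ be the attaching region, with coordinate $y$ on $D^m$. By Lemma \ref{collar}, we may assume that near this region the metric is
\[
x^{-2}\bigl(dx^2+|dy|^2+g_{S^{j-1}}\bigr).
\]
Introduce coordinates by $x=e^{-s}/\cosh r$ and $y=e^{-s}(\tanh r)\,\omega$, with $\omega\in S^{m-1}$. For $s\geq s_0$, with $s_0$ large, the metric reads
\[
dr^2+\sinh^2r\;g_{S^{m-1}}+\cosh^2r\,\bigl(ds^2+e^{2s}g_{S^{j-1}}\bigr).
\]
This is \eqref{varying} with $a=1$ over the base $[s_0,\infty)\times S^{j-1}$. We replace this base by a disc.

Let $a(s)$ equal $1$ on $[s_0,s_0+1]$, decrease slowly to $0$, and then vanish. Define $\rho(s)$ by $\rho'=a\rho$ and $\rho(s_0)=e^{s_0}$. The metric $ds^2+\rho^2g_{S^{j-1}}$ has sectional curvatures between $-a^2-a'$ and $-a^2+\rho^{-2}$. Where $a$ has become $0$, it is a cylinder of some radius $\rho_1\geq e^{s_0}$. Close it off with a fixed metric on $D^j$ having a unit cylindrical collar, scaled by $\rho_1^2$, and put $a=0$ there. We get a metric $g_B$ on a disc $B$. It satisfies \eqref{slow} if $s_0$ is large and $a',a''$ are small.

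Now replace the region $s\geq s_0$ by $\R^m\times B$ with the metric \eqref{varying}. The two metrics agree for $s_0\leq s\leq s_0+1$, so the result is smooth and $\eps$-Einstein.

For $r\geq R$, the metric \eqref{varying} multiplied by $e^{-2r}$ is a smooth metric in the variable $e^{-r}$, up to $e^{-r}=0$, and $d(e^{-r})$ has length one. This compactification is compatible with that of $C$. Hence the new metric is asymptotically hyperbolic. We have removed from $C$ a half-disc bundle around the attaching sphere and glued in $D^m\times B$, which is the given handle attachment.
\end{proof}

\subsection{An Einstein submanifold carrying the fundamental group}
Handles of index $n-1$ are not allowed in Theorem B. The next lemma lets us avoid them. It uses the familiar construction of hyperbolic manifolds from coloured right-angled polytopes; see \cite{Vesnin}.

\begin{lemma}\label{Y}
Let $M$ have dimension $n=d+3\geq5$. There are a compact connected $d$-manifold $Y$ without boundary, a metric on $Y$ with $\Ric=-2g_Y$, and an embedding $Y\times\R^3\to M$ which is surjective on fundamental groups.
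\end{lemma}

\begin{proof}
Let $e\in\{2,3\}$. Let $P$ be a right-angled hyperbolic hexagon if $e=2$, and the right-angled hyperbolic dodecahedron if $e=3$. Choose three pairwise disjoint facets $P_1,P_2,P_3$ of $P$.

Let $\Gamma$ be the $1$-skeleton of the prism over an $l$-gon. It is a trivalent graph with a Hamiltonian cycle of even length, so its edges have a proper colouring by $1,2,3$. Take one copy of $P$ for each vertex of $\Gamma$. For each edge of colour $i$, glue the two corresponding copies along $P_i$ by the identity. The result $Q_e$ is a compact hyperbolic manifold with right-angled corners, and it is a handlebody with spine $\Gamma$. A loop in $\Gamma$ reverses the orientation of $Q_e$ exactly when its length is odd. In particular $Q_e$ is orientable exactly when $l$ is even.

The boundary facets of $Q_e$ are labelled by the remaining facets of $P$, and distinct facets with the same label are disjoint. Double $Q_e$ along all the facets with one label, then double the result along all those with the next label, and so on. We obtain a compact connected hyperbolic manifold $Y_e$ without boundary.

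The double $DQ$ of a manifold with corners $Q$ along a union of disjoint facets is diffeomorphic to
\[
\{(x,y)\in Q\times\R:\ y^2=\phi(x)-\delta\},
\]
where $\phi\geq0$ is a defining function of these facets and $\delta>0$ is small. This is a two-sided hypersurface transverse to the other faces. Hence $DQ\times\R$ embeds in $Q\times\R$, respecting the remaining faces, and the embedding is surjective on $\pi_1$. Iterating, we get a $\pi_1$-surjective embedding
\begin{equation}\label{emb}
Y_e\times\R\longrightarrow Q_e\times\R .
\end{equation}

Take $l$ large, even if $M$ is orientable and odd if it is not. Then there is an epimorphism $\pi_1(\Gamma)\to\pi_1(M)$ compatible with the orientation characters. In the non-orientable case we use that $\pi_1(\Gamma)$ has a basis, and $\pi_1(M)$ a finite generating set, with exactly one orientation-reversing element. Realize this epimorphism by an embedding of $\Gamma$ in $M$. A regular neighbourhood of the image is diffeomorphic to $Q_e\times D^{n-e}$ with rounded corners. With \eqref{emb}, this gives a $\pi_1$-surjective embedding $Y_e\times\R^{n-e}\to M$. For $d=2$ or $3$ we take $Y=Y_d$.

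Suppose $d\geq4$. A surface of genus two embeds in $\R^3$. By \eqref{emb} with $l$ even, some compact hyperbolic $3$-manifold embeds in $\R^4$ as a two-sided hypersurface. Let $Y'$ be a product of such manifolds, of total dimension $d-2$. Absorbing one factor at a time, we see that $Y'\times\R$ embeds in $\R^{d-1}$. So for $Y=Y_2\times Y'$ we have embeddings
\[
Y\times\R^3\subset Y_2\times\R^{d+1}\subset M,
\]
whose composition is surjective on $\pi_1$. In all cases we scale the factors of $Y$ to have Einstein constant $-2$.
\end{proof}

\subsection{Gluing, proof of Theorem A}
Fix $\eps>0$, and choose $\delta>0$ so that $\delta$-Einstein metrics are $\eps$-pinched. Let $Y\times D^3\subset M$ be given by Lemma \ref{Y}.

\smallskip
{\sl Step 1: the part that carries the topology.} Let $D^2\times S^1$ be an unknotted solid torus in the interior of $D^3$, and let $C_0$ be the closure of $M\setminus(Y\times D^2\times S^1)$. Both $C_0$ and $\partial C_0=Y\times T^2$ are connected.

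We claim that $\pi_1(\partial C_0)\to\pi_1(C_0)$ is onto. Let $E$ be the closure of $D^3\setminus(D^2\times S^1)$. Then $C_0$ is the union of $M\setminus(Y\times\operatorname{int}D^3)$ and $Y\times E$ along $Y\times S^2$. Since $Y$ has codimension three, the first of these has the same fundamental group as $M$. That group is generated by the image of $\pi_1(Y\times S^2)$. By van Kampen's theorem, $\pi_1(Y\times E)$ maps onto $\pi_1(C_0)$. The group $\pi_1(E)=\Z$ is generated by a meridian of the solid torus, and the claim follows.

Thus the pair $(C_0,\partial C_0)$ is $1$-connected. In dimension $n\geq5$, this implies that $C_0$ can be built on a collar of its boundary without handles of index $0$ or $1$ \cite{Wall}. The dual decomposition has all its indices at most $n-2$.

Choose three disjoint closed discs $D_1,D_2,D_3$ in the interior of $D^2$. Let $F$ be the complement of their interiors, and put
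\[
C=C_0\ \sqcup\ \bigsqcup_{i=1}^3\,(Y\times D_i\times S^1),\qquad \partial C=Y\times\partial F\times S^1 .
\]
Each $Y\times D_i\times S^1$ is a disc bundle over a closed $(n-2)$-manifold, so it also has a decomposition with indices at most $n-2$. By Proposition \ref{handle}, the interior of $C$ has a $\delta$-Einstein asymptotically hyperbolic metric.

\smallskip
{\sl Step 2: the Einstein part.} For a diffeomorphism $\psi$ of $F$ which is the identity near $\partial F$, let $N(\psi)$ be its mapping torus. Its boundary is $\partial F\times S^1$. Extend $\psi$ by the identity over the discs $D_i$. The extension is isotopic to the identity of $D^2$ relative to the boundary \cite{Smale}. So filling the three inner boundary tori of $N(\psi)$ with the $D_i\times S^1$ gives $D^2\times S^1$, by a diffeomorphism which is the identity on the boundary. Therefore
\begin{equation}\label{decomp}
M\ \cong\ C\ \cup_{\,Y\times\partial F\times S^1}\ \bigl(Y\times N(\psi)\bigr)\qquad\text{for every such }\psi .
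\end{equation}
It is essential that $C$ does not depend on $\psi$.

Fix such a diffeomorphism $\psi_1$ whose mapping class is pseudo-Anosov, for example the cube of the standard pseudo-Anosov braid on three strands. By Thurston's hyperbolization theorem for mapping tori \cite{Otal}, the interior of $N(\psi_1)$ has a complete hyperbolic metric of finite volume.

Choose disjoint neighbourhoods of its four cusps, numbered $i=0,\dots,3$. Each is the quotient of $ds^2+e^{-2s}(d\xi^2+d\zeta^2)$, $s\geq0$, by a lattice. Choose the coordinates so that the boundary circle of $F$ corresponds to the lattice vector $(\ell_i,0)$, with $\ell_i>0$. Let $(x_i,y_i)$ be the vector corresponding to the factor $S^1$; then $y_i\neq0$.

For an integer $q\geq1$, the manifold $N(\psi_1^q)$ is a $q$-fold cover of $N(\psi_1)$. Its cusp lattices have bases $(\ell_i,0)$, $(qx_i,qy_i)$. Composing $\psi_1^q$ with Dehn twists about curves parallel to $\partial F$ does not change the hyperbolic manifold. It adds to the second basis vector any desired multiple of the first. We thus obtain $\psi_q$ for which the two circle factors of the $i$-th boundary torus correspond to
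\begin{equation}\label{lattice}
(\ell_i,0)\quad\text{and}\quad(x_i',\,qy_i),\qquad 0\leq x_i'\leq\ell_i .
\end{equation}
We identify $N(\psi_q)$ with the complement of the cusps $s>0$. After an isotopy, the identification is linear on each boundary torus. The product metric on $Y\times N(\psi_q)$ has $\Ric=-2g$.

\smallskip
{\sl Step 3: the choice of constants.} Let $b$ be given by Proposition \ref{enlarge}. Use coordinates $(\theta,\vartheta)\in(\R/\Z)^2$ on each component of $\partial F\times S^1$. Let $\mathcal K$ be the set of metrics on $\partial C$ which, on the $i$-th component, have the form
\begin{equation}\label{family}
g_Y+b^2(\ell_i\,d\theta+x_i'\,d\vartheta)^2+\kappa^2y_i^2\,d\vartheta^2,\qquad 0\leq x_i'\leq\ell_i,\quad 1\leq\kappa\leq2 .
\end{equation}
This set is compact, and it does not depend on $q$. Let $t_0$ be given by Lemma \ref{collar} for $C$ and $\mathcal K$. Next take $\Lambda>e^{t_0}$, together with $z$, $c$ and $s_1$, from Proposition \ref{enlarge}. Finally, since $0<z\leq1$, we can choose an integer $q\geq 1$ with $1\leq qz\leq2$.

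\smallskip
{\sl Step 4: the gluing.} To each boundary component of $Y\times N(\psi_q)$ attach the quotient of the metric of Proposition \ref{enlarge} by the lattice \eqref{lattice}. This only adds a collar, and it gives a smooth $\eps$-pinched metric on $Y\times N(\psi_q)$. On the $i$-th collar we have $\xi=\ell_i\theta+x_i'\vartheta$ and $\zeta=qy_i\vartheta$. Put $t=\log\Lambda+s_1-s$. By \eqref{end}, the metric near the new boundary is
\[
c^2\bigl(dt^2+e^{2t}\gamma\bigr),\qquad t\geq\log\Lambda,
\]
where $\gamma\in\mathcal K$ is the metric \eqref{family} with $\kappa=qz$.

By Lemma \ref{collar}, the interior of $C$ has a $\delta$-Einstein metric equal to $dt^2+e^{2t}\gamma$ for $t\geq t_0$. Remove the part $t>\log\Lambda$ and multiply the metric by $c^2$. The two pieces now fit together smoothly, and both are $\eps$-pinched. By \eqref{decomp}, their union is diffeomorphic to $M$. This proves Theorem A. \qed

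\section{The $\nEin$ invariant in low dimensions, proof of Theorem C}

\subsection{Dimension three}
By Myers \cite{Myers} and Thurston's hyperbolization theorem, a compact orientable $3$-manifold $M$ contains a knot whose complement is hyperbolic of finite volume. Choose cusp coordinates in which the meridian is the lattice vector $(\ell,0)$, and apply Proposition \ref{enlarge} with $d=0$. After scaling by $c^{-2}$, we obtain an $\eps$-pinched metric on the knot exterior. Near its boundary this metric is a hyperbolic cusp, and the meridian of the boundary torus has length $\Lambda b\ell$, which is as large as we wish.

We fill this torus as in the $2\pi$-theorem of Gromov and Thurston. On $\R^2\times\R$ consider $dr^2+f^2d\theta^2+h^2d\zeta^2$, where
\[
(f,h)=(\sinh r,\cosh r)\ \text{ for } r\leq R,\qquad f=h=\tfrac12e^r\ \text{ for } r\geq R+1,
\]
and $f,h$ are interpolated by $\chi_0$ in between. By \eqref{umbilic}, this metric is $\eps$-pinched for large $R$. For large $\Lambda$ there is $r_1>R+1$ with $\pi e^{r_1}=\Lambda b\ell$. The quotient of $\{r\leq r_1\}$ by a suitable screw motion is a solid torus whose boundary is isometric to ours, with matching meridians. Gluing it in gives an $\eps$-pinched metric on $M$. Hence $\nEin(M)\leq4$.

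Suppose that $\nEin(M)<4$. By \eqref{schouten}, some metric has $A<0$. In dimension three, the sectional curvature of the plane with orthonormal basis $u,v$ is $A(u,u)+A(v,v)$, so it is negative. Then $M$ is aspherical and $\pi_1(M)$ contains no $\Z^2$. By the geometrization theorem \cite{MT}, $M$ is hyperbolic, and so $\nEin(M)=3$. This proves part (1).

\subsection{Dimension four}
If $\nEin(M)<6$, then some metric has $A<0$, and hence $\sigma_2(A)>0$. The Gauss--Bonnet and signature formulas \cite{Besse} give
\[
2\chi(M)\pm3\tau(M)=\frac1{4\pi^2}\int_M\bigl(2|W^\pm|^2+4\sigma_2(A)\bigr)\,d\mathrm{vol}>0 .
\]
This proves part (2). \qed

\smallskip
The proof of Theorem A breaks down for $n=4$ because $Y$ would be a circle, which has no metric of negative Ricci curvature.

\section{Final remarks and open questions}

\subsection{The exceptional eigenvalue}
We do not know whether the bound $n+\sqrt{n-2}$ is optimal in any dimension $n\geq5$. It arises in one place only. The cusp in Proposition \ref{enlarge} grows relative to its curvature scale when $\sigma>1$, and $\sigma_*(w)>1$ means $w>1+\sqrt{n-2}$. The rest of the metric is Einstein or arbitrarily close to Einstein.

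Is there a compact manifold of dimension $n\geq5$ with $\nEin(M)>n$? Such a manifold would have no negative Einstein metric. By Corollary A, an obstruction of this kind must be sensitive to a single Ricci eigenvalue that is about $\sqrt n$ times the others.

\subsection{Pointwise and uniform pinching}
The inequalities \eqref{pinched} compare eigenvalues at the same point, as Labbi's invariants do. The scalar curvature of our metrics varies by a large factor along the modified cusps. So Theorem A does not contain Lohkamp's uniform bounds. Can \eqref{pinched} be achieved with almost constant scalar curvature?

\subsection{Four-manifolds}
Is $\nEin(M)\leq6$ for every compact $4$-manifold? By Theorem C, this would determine the invariant of every oriented $4$-manifold that violates the strict Hitchin--Thorpe inequality.

\end{document}
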